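\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{Prop}[theo]{Proposition}
\newtheorem{Coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{Exam}[theo]{Example}
\newtheorem{Def}[theo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PS}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

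\title[A Lefschetz theorem for quadrics]{A Lefschetz theorem for quadrics and unramified Witt groups of isotropic Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC classes: 11E81, 14C25, 14F42, and 14M15.}

\begin{document}

\begin{abstract}
We prove that the quadric of any quadratic form of dimension greater than $2^{b+1}$ has the same integral motivic cohomology in weight $b$ as its ambient projective space. This bound is optimal for every $b$. It follows that the Chow group of codimension $p$ of a quadric is torsion-free once the dimension is large with respect to $p$, as Karpenko conjectured. We also determine, in a stable range, the unramified cohomology and the unramified Witt rings of quadrics, isotropic Grassmannians and spinor varieties of forms that need not be split. The proof combines Voevodsky's contraction of the Milnor operations with an instability property of Steenrod squares.
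\end{abstract}
\maketitle

\section{Introduction}

Witt groups have been computed for a growing list of split homogeneous varieties. Balmer and Calm\`es treated Grassmannians \cite{BC12}, Hudson, Martirosian and Xie treated spinor varieties \cite{HMX}, and Huang and Xie treated Lagrangian Grassmannians \cite{HX}; see \cite{HZ} for algebraically closed fields. These computations depend on a decomposition into cells. In \cite{HMX}, for instance, the quadratic form is required to have a complete isotropic flag. Anisotropic forms are much harder, and although there are exact sequences for the Witt groups of their quadrics \cite{Xie}, the \emph{unramified Witt ring}
\[ W_\nr(X)=\ker\Big(W(F(X))\longrightarrow \bigoplus_{x\in X^{(1)}}W(F(x))\Big) \]
of a quadric $X$ over a field $F$ is poorly understood. This is the ring that appears in descent problems for quadratic forms \cite{Kahn}. It is filtered by the ideals $I^n_\nr(X)=W_\nr(X)\cap I^n(F(X))$, whose successive quotients embed in the unramified cohomology groups $H^n_\nr(X,\Z/2)$. These groups are in turn tied to the torsion in the Chow groups of $X$, which can be infinite \cite{KM}.

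One expects all such phenomena to disappear, in any fixed degree, when the dimension of the form $q$ is large. Let $X_q$ denote its quadric. Karpenko showed that $\CH^p(X_q)$ is torsion-free for $p=2,3,4$ as soon as $\dim q$ exceeds $8$, $12$, $24$ respectively, and he conjectured that such a bound exists for every $p$ \cite{Kar90,Kar95}. Sechin and Semenov controlled the torsion for forms in a high power of the fundamental ideal \cite{SS}. Kahn, Rost and Sujatha studied the map from $H^n(F)$ to $H^n_\nr(X_q)$ for $n\le4$ and found it to be bijective for large $q$ (cf.\ \cite{KRS} and \cite{Izh}). In arbitrary degree, Orlov, Vishik and Voevodsky proved that it is injective if $\dim q>2^n$ \cite{OVV}, and Kahn and Sujatha dealt with the cokernel for Pfister quadrics \cite{KS}. To our knowledge, no bound valid for all forms was available for torsion-freeness when $p\geq5$, or for surjectivity when $n\geq5$.

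We obtain such bounds in all degrees from the following Lefschetz theorem for motivic cohomology.

\begin{theo}\label{thm:main}
Let $Y$ be a smooth scheme over a field of characteristic different from $2$, and let $b\geq0$. Let $(V,q)$ be a non-degenerate quadratic bundle on $Y$ of rank greater than $2^{b+1}$, with quadric bundle $\iota\colon X_q\hookrightarrow\PS(V)$. Then
\[ \iota^*\colon H^{a,b}(\PS(V),\Z)\longrightarrow H^{a,b}(X_q,\Z) \]
is an isomorphism for every $a\in\Z$.
\end{theo}

For every $b$, the conclusion fails for some form of dimension $2^{b+1}$ (Proposition \ref{prop:pfister}). The first part of the next statement is Karpenko's conjecture.

\begin{Coro}\label{cor:chow}
Let $q$ be a form over a field $F$ with $\dim q>2^{p+1}$.
\begin{enumerate}
\item The group $\CH^p(X_q)$ is infinite cyclic, generated by the $p$-th power of the hyperplane class.
\item For every smooth $F$-scheme $Y$, the map $\CH^p(Y)\to\CH^p(Y_{F(X_q)})$ is surjective.
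\end{enumerate}
\end{Coro}

Part (2) should be compared with Vishik's theorem on rationality of cycles \cite{Vis}. That theorem holds in a much larger range of codimensions, but concerns the images of cycles modulo $2$ over an algebraic closure.

Write $OG(k,q)$ for the variety of totally isotropic subspaces of dimension $k$, where $1\le k\le\frac12\dim q$. Thus $OG(1,q)=X_q$, and the spinor varieties are the components of $OG(k,q)$ for $\dim q=2k$.

\begin{theo}\label{thm:witt}
Let $G$ be a connected component of $OG(k,q)$ and let $n\geq1$. Assume that
\[ \textnormal{(a)}\quad \dim q>2^n+2(k-1) \qquad\text{or}\qquad \textnormal{(b)}\quad q\in I^{n+1}(F). \]
Then, for all $i\le n$ and all $m$ invertible in $F$, extension of scalars gives isomorphisms
\[ H^i(F,\mu_m^{\otimes(i-1)})\xrightarrow{\ \cong\ }H^i_\nr(G,\mu_m^{\otimes(i-1)})
\qquad\text{and}\qquad
W(F)/I^{n+1}(F)\xrightarrow{\ \cong\ }W_\nr(G)/I^{n+1}_\nr(G). \]
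\end{theo}

\begin{Exam}
Suppose that $q$ lies in $I^{n+1}(F)$ but not in $I^{n+2}(F)$, with $n\geq1$, and let $G$ be one of its spinor varieties. By Theorem \ref{thm:witt}, the rings $W(F)$ and $W_\nr(G)$ agree modulo the $(n+1)$-st step of their filtrations. They differ at the next step, because $q$ is hyperbolic over $F(G)$.
\end{Exam}

The main work is a vanishing theorem for the reduced \v Cech simplicial scheme of a quadric (Theorem \ref{thm:cech}). Voevodsky \cite{V03b} showed that the Milnor operations $Q_0,\dots,Q_r$ are exact on its motivic cohomology when $\dim q>2^r$. The idea of deducing that composites of these operations are injective is also his, and it is central to \cite{OVV} and \cite{KS}. For Pfister quadrics, Rost's decomposition of the motive then controls the group in which the composite lands. No such description is available for a general quadric. We observe instead that, on any simplicial smooth scheme, $Q_0Q_1\cdots Q_r$ sends classes of weight less than $r$ to combinations of classes with coefficients of positive weight from the base field. This is incompatible with the linearity of Voevodsky's contracting homotopies, unless there are no classes of such small weight. The instability property behind this observation is proved in the appendix. It is closely related to the comparison of motivic and simplicial operations in \cite{BJ} and \cite{GW}.

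We do not determine the best bounds for the individual groups. The cases $p\le3$ and the Pfister quadrics suggest that $\dim q>4p$ might suffice in Corollary \ref{cor:chow}(1), cf.\ \cite{Kar95}. This is false: Proposition \ref{prop:albert} gives torsion in $\CH^p(X_q)$ with $\dim q=6p-6$ for infinitely many $p$. A large gap remains between this and $2^{p+1}$. Kahn's descent conjecture \cite{Kahn}, which asks for the descent of forms rather than of Witt classes, is not settled by our results either.\\

\noindent\textbf{Convention}. Fields have characteristic different from $2$, forms are non-degenerate, and smooth schemes are separated and of finite type. We write $H^{a,b}(-,A)$ for motivic cohomology of degree $a$ and \emph{weight} $b$. It vanishes for $b<0$. We use its standard properties \cite{MVW}, the Beilinson--Lichtenbaum theorem \cite{V03b,V11}, and the isomorphisms $e^n\colon I^n(F)/I^{n+1}(F)\to H^n(F,\Z/2)$ of \cite{OVV}. Our reference for quadratic forms is \cite{EKM}.

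\section{Geometry of quadrics}

\subsection{Quadric bundles}
Let $(V,q)$ be a quadratic bundle on a smooth $F$-scheme $Y$. Denote by $C^{a,j}(q)$ the integral motivic cohomology of the pair $(\PS(V),X_q)$, so that there is an exact sequence
\[ \cdots\to C^{a,j}(q)\to H^{a,j}(\PS(V),\Z)\xrightarrow{\iota^*}H^{a,j}(X_q,\Z)\to C^{a+1,j}(q)\to\cdots. \]

\begin{Def}
We call $q$ \emph{$b$-acyclic} if $C^{a,j}(q)=0$ for all $a$ and all $j\le b$.
\end{Def}

In this case $\iota^*$ is also bijective in weights $\le b$ with coefficients in $\Z/2$. Every form is $(-1)$-acyclic.

\begin{lem}\label{lem:fibres}
If the form $q_{F(y)}$ is $b$-acyclic for every point $y\in Y$, then $q$ is $b$-acyclic.
\end{lem}
\begin{proof}
Filter the cohomology of the pair by the codimension of supports in $Y$. Both $\PS(V)$ and $X_q$ are smooth over $Y$, so their purity isomorphisms are compatible with $\iota^*$. We obtain a spectral sequence with finitely many columns
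\[ E_1^{s,t}=\bigoplus_{y\in Y^{(s)}}C^{t-s,\,j-s}(q_{F(y)})\ \Longrightarrow\ C^{s+t,\,j}(q), \]
whose first page vanishes for $j\le b$.
\end{proof}

\subsection{Isotropic quadrics}
Splitting off a hyperbolic plane $\mathbb H$ lowers the weight by one.

\begin{lem}\label{lem:isotropic}
Let $q=\mathbb H\perp q'$ be a form over a field, with $\dim q'>b\geq0$. If $q'$ is $(b-1)$-acyclic, then $q$ is $b$-acyclic.
\end{lem}
\begin{proof}
Write $q=x_0x_1+q'(v)$ with $v\in V'$, and put $D=\dim q'=\dim X_q$. Let $o$ be the point $(0:1:0)$. Its codimension in $X_q$ and in $\PS(V)$ exceeds $b$, so removing it does not change the cohomology in weights $j\le b$.

Away from $o$, the hyperplane $Z=\{x_0=0\}$ is transversal to $X_q$. The projection $Z\smallsetminus o\to\PS(V')$ is an affine line bundle, and the preimage of $X_{q'}$ is $(Z\cap X_q)\smallsetminus o$. The complements of $Z$ in $\PS(V)$ and in $X_q$ are affine spaces of dimensions $D+1$ and $D$, so the pair that they form has no cohomology. The Gysin sequences and homotopy invariance now give $C^{a,j}(q)\cong C^{a-2,j-1}(q')$ for $j\le b$.
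\end{proof}

\subsection{The \v Cech simplicial scheme}\label{sec:cech}
Let $q$ be a form of dimension at least $3$ on an $F$-vector space $V$, and put $X=X_q$. Let $\X$ be the simplicial scheme with terms $X^{s+1}$, $s\geq0$, and let $\tX$ be the cone of $\X_+\to(\Spec F)_+$. We recall three facts from \cite{V03b}.
\begin{enumerate}
\item The projection $X\times\X\to X$ is a weak equivalence. If $X$ has a rational point, then $\tX$ is contractible.
\item The map $\X\to\Spec F$ induces an isomorphism on \'etale cohomology.
\item The groups $\tH^{a,b}(\tX,\Z)$ are killed by $2$. This follows from (1) by a transfer argument, since $X$ has a point over an extension of degree at most $2$.
\end{enumerate}
As $H^{a,b}(F,A)=0$ for $a>b$, the long exact sequence of the cone gives
\begin{equation}\label{eq:shift}
H^{a,b}(\X,A)\cong\tH^{a+1,b}(\tX,A)\qquad\text{for }a>b.
\end{equation}
Let $h$ denote the hyperplane class.

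\begin{lem}\label{lem:reduction}
Suppose that $q_E$ is $b$-acyclic for every extension $E/F$ over which $q$ is isotropic. Let $A$ be $\Z$ or $\Z/2$. For all $a$ and all $j\le b$, the map
\[ \bigoplus_{0\le i<\dim q}H^{a-2i,\,j-i}(\X,A)\longrightarrow H^{a,j}(X,A),\qquad (x_i)\longmapsto\sum_i h^i\cdot x_i|_X, \]
is an isomorphism.
\end{lem}
\begin{proof}
The form $q$ is isotropic over every residue field of $X^{s+1}$. By Lemma \ref{lem:fibres}, the inclusion $X\times X^{s+1}\to\PS(V)\times X^{s+1}$ induces an isomorphism on cohomology in weights $\le b$, for every $s$. Hence so does $X\times\X\to\PS(V)\times\X$. It remains to apply (1) and the projective bundle formula.
\end{proof}

The next lemma is well known (cf.\ \cite{KS} and \cite{OVV}).

\begin{lem}\label{lem:unramified}
For $n\geq1$ and $m$ invertible in $F$, there is an exact sequence
\[ 0\to H^{n,n-1}(\X,\Z/m)\to H^n(F,\mu_m^{\otimes(n-1)})\to H^n_\nr(X,\mu_m^{\otimes(n-1)})\to H^{n+1,n-1}(\X,\Z/m). \]
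\end{lem}
\begin{proof}
Put $\mu=\mu_m^{\otimes(n-1)}$, and let $\varepsilon$ be the morphism from the \'etale to the Zariski site. The Beilinson--Lichtenbaum theorem gives a triangle
\[ \Z/m(n-1)\to R\varepsilon_*\mu\to\tau_{\geq n}R\varepsilon_*\mu. \]
Taking its cohomology on $\X$ and using (2), we get the stated sequence with $H^0(\X,R^n\varepsilon_*\mu)$ as its third term. By the Bloch--Ogus theorem, this group consists of the classes $u\in H^n_\nr(X,\mu)$ whose two pullbacks to $F(X\times X)$ agree.

This condition is automatic. Indeed, the generic fibre of $p_1\colon X\times X\to X$ is an isotropic quadric, hence a rational variety. The unramified class $p_1^*u-p_2^*u$ is therefore constant on it, and it vanishes at the point given by the diagonal.
\end{proof}

\subsection{Isotropic flags}\label{sec:flags}
Let $Fl_j$ be the variety of flags $U_1\subset\dots\subset U_j$ of totally isotropic subspaces of $V$ with $\dim U_i=i$. Then $Fl_0=\Spec F$, and $Fl_{j+1}\to Fl_j$ is the quadric bundle of $U_j^\perp/U_j$. This bundle has rank $\dim q-2j$, and its fibres are Witt equivalent to scalar extensions of $q$.

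Let $G$ be a component of $OG(k,q)$. If $2k<\dim q$, put $k'=k$. If $2k=\dim q$ and $q$ has trivial discriminant, put $k'=k-1$. In the second case, an isotropic subspace of dimension $k-1$ lies in exactly one Lagrangian from each component. Hence, in both cases, $Fl_{k'}$ is the complete flag bundle of the tautological bundle on $G$. In particular it is stably birational to $G$. The ranks $\dim q-2j$ for $j<k'$ are at least $3$.

\section{Cohomology and Witt groups of large quadrics}

\subsection{Some preliminary results}\label{sec:prelim}
In this subsection $F$ is perfect, and cohomology has coefficients in $\Z/2$. Put $\MM=H^{*,*}(F,\Z/2)$, and let $\mm\subset\MM$ be the ideal spanned by the elements of positive weight. Thus $\MM/\mm=\Z/2$. The following facts are proved in \cite{V03a}; see also \cite{HKO}.

\begin{theo}[Steenrod operations]\label{thm:steenrod}
The reduced cohomology of pointed motivic spaces carries natural operations $P^n=Sq^{2n}$ of bidegree $(2n,n)$ and $Q_i$ of bidegree $(2^{i+1}-1,2^i-1)$, which commute with suspension. Here $P^0$ is the identity and $Q_0$ is the Bockstein.
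\begin{enumerate}
\item If $z$ has bidegree $(a,b)$, $n>a-b$ and $n\geq b$, then $P^nz=0$.
\item These operations belong to the motivic Steenrod algebra, which satisfies a Cartan formula. It is a free $\MM$-module with a basis dual to the monomials $\prod_{i\geq0}\tau_i^{e_i}\prod_{j\geq1}\xi_j^{r_j}$, where $e_i\in\{0,1\}$ and $r_j\geq0$. The operations $Q_i$, $P^n$ and $Q_iP^n$ are dual to $\tau_i$, $\xi_1^n$ and $\tau_i\xi_1^n$.
\item In the dual algebra one has $\tau_i^2\equiv0$ modulo $\mm$. Composition of operations is dual to the coproduct
\[ \Delta\xi_k=\sum_{i=0}^k\xi_{k-i}^{2^i}\otimes\xi_i,\qquad \Delta\tau_k=\tau_k\otimes1+\sum_{i=0}^k\xi_{k-i}^{2^i}\otimes\tau_i\qquad(\xi_0=1). \]
\end{enumerate}
\end{theo}

\begin{theo}[Contraction of the Milnor operations]\label{thm:contraction}
Let $q$ be anisotropic with $\dim q>2^r$, $r\geq1$, and put $N=\tH^{*,*}(\tX)$. Then $\ker Q_0=\operatorname{im}Q_0$ on $N$. For $1\le i\le r$ there is an $\MM$-linear map $\phi_i\colon N\to N$, of bidegree opposite to that of $Q_i$, such that
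\[ \phi_iQ_i+Q_i\phi_i=\mathrm{id}. \]
\end{theo}

The assertion about $Q_0$ follows from fact (3) of Section \ref{sec:cech}. The maps $\phi_i$ are the contracting homotopies constructed in the proof of \cite[Theorem 3.2]{V03b}. We recall their definition, because we need their linearity. Put $d=2^i-1$ and choose a smooth subquadric $Z\subset X$ of dimension $d$. Its additive characteristic number $2(d+2-2^d)$ is not divisible by $4$, which is the hypothesis of that theorem. Let $\nu$ be a stable normal bundle of $Z$, of rank $e$, and let $B$ be the cone of the collapse map $T^{e+d}\to\mathrm{Th}(\nu)$, where $T$ is the Tate sphere. The Thom class extends to a class $\gamma\in\tH^{2e,e}(B)$. Since $\mathrm{Th}(\nu)\wedge\tX$ is contractible, the map $B\wedge\tX\to\Sigma T^{e+d}\wedge\tX$ is an equivalence. Then $\phi_i(x)$ is the class that corresponds to $\gamma\wedge x$ under this equivalence and the suspension isomorphism. Each of these steps is $\MM$-linear.

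Our last ingredient removes the condition on the degree from Theorem \ref{thm:steenrod}(1), at the price of working modulo $\mm$. It is proved in the appendix.

\begin{theo}[Instability]\label{thm:instability}
Let $\Y$ be a pointed simplicial smooth scheme and let $z\in\tH^{a,b}(\Y)$, with $a$ arbitrary. If $n>b$, then $P^nz\in\mm\cdot\tH^{*,*}(\Y)$.
\end{theo}

\subsection{Milnor operations in small weights}
We keep the assumptions of Section \ref{sec:prelim}. Let $\Y$ be a pointed simplicial smooth scheme, and put
\[ N=\tH^{*,*}(\Y),\qquad \overline N=N/\mm N. \]
Steenrod operations do not lower weights, so they preserve $\mm$. By the Cartan formula they preserve $\mm N$, and hence they act on $\overline N$.

\begin{lem}\label{lem:relations}
On $\overline N$, the operations $Q_i$ commute with each other and have square zero. Moreover, for $r\geq1$,
\[ Q_0\,P^{2^r-1}\,Q_0Q_1\cdots Q_{r-1}=Q_0Q_1\cdots Q_r. \]
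\end{lem}
\begin{proof}
The action factors through the Steenrod algebra modulo $\mm$. By Theorem \ref{thm:steenrod}, this quotient is dual to the Hopf algebra $\Lambda(\tau_0,\tau_1,\dots)\otimes\Z/2[\xi_1,\xi_2,\dots]$ with the displayed coproduct. The following computation is therefore the one that Milnor makes at odd primes \cite{Mil}.

For $i\ne j$, the only monomial whose coproduct contains $\tau_i\otimes\tau_j$ is $\tau_i\tau_j$. No coproduct of a monomial contains $\tau_i\otimes\tau_i$. This proves the first assertion. The only monomials whose coproducts contain $\xi_1^n\otimes\tau_i$ are $\tau_i\xi_1^n$ and, if $n\geq2^i$, $\tau_{i+1}\xi_1^{n-2^i}$. Hence, for $n\geq2^i$,
\[ P^nQ_i=Q_iP^n+Q_{i+1}P^{n-2^i},\qquad\text{and so}\qquad Q_iP^nQ_i=Q_iQ_{i+1}P^{n-2^i}. \]
Apply the second identity successively for $i=0,\dots,r-1$. The exponent of $P$ drops by $1+2+\dots+2^{r-1}=2^r-1$ in total, which gives the formula.
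\end{proof}

\begin{Prop}\label{prop:top}
If $x\in\overline N$ has weight $b<r$, then $Q_0Q_1\cdots Q_r\,x=0$.
\end{Prop}
\begin{proof}
We may assume that $b\geq0$. The class $y=Q_0\cdots Q_{r-1}x$ has weight
\[ b+\sum_{i=0}^{r-1}(2^i-1)=(2^r-1)+(b-r)<2^r-1. \]
Thus $P^{2^r-1}y=0$ in $\overline N$ by Theorem \ref{thm:instability}, and Lemma \ref{lem:relations} applies.
\end{proof}

\subsection{The vanishing theorem}
The field $F$ is now arbitrary.

\begin{theo}\label{thm:cech}
Let $\dim q>2^r$ with $r\geq1$, and let $A$ be $\Z$ or $\Z/m$. Then
\[ \tH^{a,b}(\tX,A)=0\qquad\text{for all $a$ and all }b<r. \]
Equivalently, $H^{a,b}(F,A)\to H^{a,b}(\X,A)$ is an isomorphism in this range.
\end{theo}
\begin{proof}
The integral groups are killed by $2$, so they embed in the groups with coefficients in $\Z/2$. Their vanishing in all degrees implies the vanishing with coefficients in $\Z/m$. It is therefore enough to take $A=\Z/2$. Purely inseparable extensions of the base field do not change the motivic cohomology of smooth schemes with these coefficients, so we may assume that $F$ is perfect. We may also assume that $q$ is anisotropic.

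Put $N=\tH^{*,*}(\tX,\Z/2)$. Suppose that the statement fails, and let $b<r$ be the least weight in which $N$ is non-zero. Then $\mm N$ is zero in weight $b$, so $N^{*,b}=\overline N^{*,b}$.

Let $1\le i\le r$. Being $\MM$-linear, the homotopy $\phi_i$ of Theorem \ref{thm:contraction} passes to $\overline N$. If $z\in\overline N$ has weight less than $b+2^i-1$, then $\phi_iz$ has weight less than $b$ and so vanishes. Hence $z=\phi_iQ_iz$, and we conclude that
\begin{equation}\label{eq:injective}
Q_i\text{ is injective on }\overline N\text{ in weights less than }b+2^i-1.
\end{equation}

Now let $x\in N^{a,b}$ and suppose that $Q_0x\neq0$. For $1\le i\le r$, the class $Q_{i-1}\cdots Q_0x$ has weight $b+2^i-1-i$. Applying \eqref{eq:injective} for $i=1,\dots,r$ in turn, we find that $Q_r\cdots Q_0x\ne0$ in $\overline N$. This contradicts Proposition \ref{prop:top}.

Thus $Q_0$ vanishes on all of $N^{*,b}$. Since $Q_0$ preserves weights and is exact on $N$, it follows that $N^{*,b}=0$, contrary to the choice of $b$.
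\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We show by induction on $b\geq0$ that every quadratic bundle of rank greater than $2^{b+1}$, over any base field, is $b$-acyclic. By Lemma \ref{lem:fibres}, it suffices to consider a form $q$ over a field $F$.

Let $E/F$ be an extension over which $q$ is isotropic, and write $q_E=\mathbb H\perp q'$. Then $\dim q'\geq2^{b+1}-1>b$. The form $q'$ is $(b-1)$-acyclic. For $b=0$ this is automatic, and for $b\geq1$ it follows from the induction hypothesis, because $2^{b+1}-1>2^b$. By Lemma \ref{lem:isotropic}, the form $q_E$ is $b$-acyclic.

Hence Lemma \ref{lem:reduction} applies. For $j\le b$, the map $\iota^*$ is the composite
\[ H^{a,j}(\PS(V),\Z)=\bigoplus_iH^{a-2i,\,j-i}(F,\Z)\longrightarrow\bigoplus_iH^{a-2i,\,j-i}(\X,\Z)\xrightarrow{\ \cong\ }H^{a,j}(X_q,\Z). \]
The first arrow is an isomorphism by Theorem \ref{thm:cech} with $r=b+1$.\qed

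\begin{proof}[Proof of Corollary \ref{cor:chow}]
Part (1) is the case $Y=\Spec F$ and $(a,b)=(2p,p)$. For general $Y$, the theorem gives
\[ \CH^p(Y\times X_q)=\bigoplus_{i=0}^ph^i\cdot\CH^{p-i}(Y). \]
The restriction map to $\CH^p(Y_{F(X_q)})$ is surjective and kills the summands with $i>0$. This proves (2).
\end{proof}

\begin{remark}
Applying Theorem \ref{thm:main} along the tower of Section \ref{sec:flags} shows that $\CH^p(Fl_k)$ is free if $\dim q>2^{p+1}+2(k-1)$. So is its subgroup $\CH^p(OG(k,q))$.

The theorem also applies to the Zariski sheaves $\mathbf W/\mathbf I^{b+1}$, twisted by any line bundle on $\PS(V)$. Their graded pieces $\mathbf I^j/\mathbf I^{j+1}$, for $j\le b$, are the cones of the maps $\Z/2(j-1)[j]\to\Z/2(j)[j]$. Hence $\iota^*$ is an isomorphism on all their cohomology groups when $\dim q>2^{b+1}$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:witt}}
Abbreviate $H^i(-,\mu_m^{\otimes(i-1)})$ to $H^i(-)$. Let $\varphi$ be a form of dimension at least $3$ over a field $E\supset F$, and assume that $\varphi$ is isotropic or that $\dim\varphi>2^n$. Then
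\begin{equation}\label{eq:onequadric}
H^i(E)\xrightarrow{\ \cong\ }H^i_\nr(X_\varphi)\qquad\text{for }i\le n.
\end{equation}
Indeed, for $i=0$ this holds because $X_\varphi$ is geometrically connected. For $1\le i\le n$, consider the two outer groups in Lemma \ref{lem:unramified}. They have weight $i-1<n$ and degree greater than their weight. They vanish by \eqref{eq:shift} together with Theorem \ref{thm:cech}, or with the contractibility of $\tX$ if $\varphi$ is isotropic.

Now take the tower $Fl_{k'}\to\dots\to Fl_0$ of Section \ref{sec:flags}. It is defined because $2k<\dim q$ under (a), while the discriminant is trivial under (b). Every fibre of $Fl_{j+1}\to Fl_j$, for $j<k'$, is the quadric of a form $\varphi$ as above. Under (a) this is clear. Under (b) it follows from the Arason--Pfister theorem, by which a non-zero anisotropic form in $I^{n+1}$ has dimension at least $2^{n+1}$.

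Let $u\in H^i_\nr(Fl_{j+1})$ with $i\le n$. By \eqref{eq:onequadric} for the generic fibre, $u$ comes from a unique class $v\in H^i(F(Fl_j))$. Let $y\in Fl_j$ have codimension one. Since the fibration is smooth, the residue of $u$ along the fibre over $y$ is the image of the residue $\partial_yv\in H^{i-1}(F(y))$. By the injectivity in \eqref{eq:onequadric} for this fibre, $\partial_yv=0$. Thus $H^i_\nr(Fl_j)\cong H^i_\nr(Fl_{j+1})$. As unramified cohomology is a stable birational invariant, we obtain
\[ H^i(F)\cong H^i_\nr(Fl_{k'})\cong H^i_\nr(G). \]

Finally take $m=2$. The invariants $e^i$ commute with residues, so there are maps
\[ I^i(F)/I^{i+1}(F)\longrightarrow I^i_\nr(G)/I^{i+1}_\nr(G)\xrightarrow{\ e^i\ }H^i_\nr(G,\Z/2). \]
The second map is injective, and for $i\le n$ the composite is bijective. Hence the first map is bijective for $i\le n$, which proves the assertion about Witt rings.\qed

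\subsection{Two families of examples}
We first check that the bounds in our theorems are the right ones.

\begin{Prop}\label{prop:pfister}
For each $b\geq0$, the conclusion of Theorem \ref{thm:main} fails for some form of dimension $2^{b+1}$.
\end{Prop}
\begin{proof}
For $b\le1$, take $q$ hyperbolic, so that $\CH^b(X_q)$ has rank two. For $b\geq2$, let $q$ be an anisotropic $(b+1)$-fold Pfister form. Its symbol is non-zero and dies over $F(X_q)$, so $H^{b+1,b}(\X,\Z/2)\neq0$ by Lemma \ref{lem:unramified}. Since $2^{b+1}-2>2^b$, Theorem \ref{thm:main} and Lemma \ref{lem:isotropic} show that the hypothesis of Lemma \ref{lem:reduction} holds. As $H^{b+1,b}(F,\Z/2)=0$, that lemma shows that $\iota^*$ is not surjective on $H^{b+1,b}(-,\Z/2)$. It therefore cannot be bijective on all the integral groups of weight $b$.
\end{proof}

Pfister forms likewise show that the bound $2^n$ in Theorem \ref{thm:witt} cannot be lowered for quadrics. The next family begins with a $12$-dimensional form having torsion in $\CH^3$, a phenomenon found in \cite{Kar95}. The unramified class used in the proof is modelled on the one known for Albert quadrics \cite{KRS}.

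\begin{Prop}\label{prop:albert}
Let $s\geq2$ and $p=2^{s-1}+1$. There is a form $q$ of dimension $3\cdot2^s=6p-6$ such that $H^{s+2}(F,\Z/2)\to H^{s+2}_\nr(X_q,\Z/2)$ is not surjective and $\CH^p(X_q)$ has non-zero torsion.
\end{Prop}
\begin{proof}
Let $F$ be the iterated Laurent series field over $\mathbb C$ in the $s+3$ variables $t_1,\dots,t_{s-1},x_1,\dots,x_4$. Cohomology has coefficients in $\Z/2$ throughout. The ring $H^*(F)$ is the exterior algebra on the classes of the variables. So, for a non-square $e$, a class $\alpha$ dies over $F(\sqrt e)$ if and only if $(e)\alpha=0$. Put
\[ \pi=\pf{t_1,\dots,t_{s-1}},\qquad q=\pi\otimes\langle x_1,x_2,x_1x_2,x_3,x_4,x_3x_4\rangle\in I^{s+1}(F),\qquad X=X_q. \]

\emph{Step 1: an unramified class.} Let $E/F$ be an extension over which $q$ is isotropic. Since $q$ is a multiple of $\pi$, the Witt index of $q_E$ is at least $2^{s-1}$. By the Arason--Pfister theorem,
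\begin{equation}\label{eq:splitting}
q_E\cong2^{s-1}\mathbb H\perp\lambda\sigma_E
\end{equation}
for a scalar $\lambda$ and a unique, possibly hyperbolic, $(s+1)$-fold Pfister form $\sigma_E$. The classes $u_E=e^{s+2}(q_E-\sigma_E)$ are compatible with field extensions.

Put $u=u_{F(X)}$. Its two pullbacks to $F(X\times X)$ agree. For a prime divisor $D\subset X$, the class $p_2^*u$ is unramified along $D\times X$, so $\partial_Du$ dies over $F(D)(X)$. This field is purely transcendental over $F(D)$. Hence $u$ is unramified.

\emph{Step 2: the class $u$ is not constant.} Suppose that $u$ comes from $\alpha\in H^{s+2}(F)$. Then $u_E=\alpha_E$ for every $E$ as above, because $E(X)/E$ is purely transcendental. Over $F(\sqrt{x_1})$ and over $F(\sqrt{x_3})$, the form $q$ is Witt equivalent to a Pfister form, so $u_E=0$. Thus $(x_1)\alpha=(x_3)\alpha=0$, and $\alpha$ dies over $E=F(\sqrt{x_1x_3})$. But over this field $q$ is Witt equivalent to $x_2\,\pi\otimes\pf{x_1,x_2x_4}$, which gives
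\[ u_E=(t_1)\cdots(t_{s-1})(x_1)(x_2)(x_4)\ne0. \]
This contradiction proves the first assertion.

\emph{Step 3: a torsion cycle.} By Lemma \ref{lem:unramified} there is a non-zero class $y\in H^{s+3,s+1}(\X)$. A class in $H^{s+2}(F)$ that dies over $F(X)$ also dies when the square root of any one variable is adjoined, since $q$ then becomes isotropic. It is thus annihilated by all $s+3$ generators of $H^*(F)$, and so it is zero. Therefore $H^{s+2,s+1}(\X)=0$.

Use \eqref{eq:shift} to regard $y$ as an element of $N=\tH^{*,*}(\tX)$. The exactness of $Q_0$ gives $Q_0y\neq0$. By Theorem \ref{thm:cech}, $N$ vanishes in weights $\le s$. As in \eqref{eq:injective}, it follows that $Q_i$ is injective on $N$ in weights less than $s+2^i$, for $1\le i\le s+1$. Hence
\[ 0\neq Q_{s-2}\cdots Q_0\,y\in N^{2p+1,p}\cong H^{2p,p}(\X). \]

The form $\lambda\sigma_E$ in \eqref{eq:splitting} has dimension $2^{s+1}>4$, so it is $1$-acyclic. Applying Lemma \ref{lem:isotropic} $2^{s-1}$ times shows that $q_E$ is $p$-acyclic. By Lemma \ref{lem:reduction}, the group $\CH^p(X)/2$ contains $\Z/2\cdot h^p\oplus H^{2p,p}(\X)$, and so it is not cyclic. Since $2p<\dim X$, the quotient of $\CH^p(X)$ by its torsion subgroup is cyclic. The torsion subgroup is therefore non-zero.
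\end{proof}

\appendix
\section{Steenrod squares and Eilenberg--MacLane spaces}

We prove Theorem \ref{thm:instability}. The field $F$ is perfect, $\Lambda=\Z/2$, and $\tM(\Y)$ denotes the reduced motive of a pointed motivic space in the category $DM^{\mathrm{eff}}(F,\Lambda)$.

\subsection{Tate motives}
Fix $b\geq0$. For $m\geq0$, let $K_m$ be the Eilenberg--MacLane space representing $\tH^{2b+m,b}(-,\Lambda)$, and let $\kappa_m$ be its universal class. The following result is due to Voevodsky \cite{V10} in characteristic zero, and to Hoyois, Kelly and {\O}stv{\ae}r \cite[Section 3]{HKO} in general.

\begin{theo}\label{thm:EM}
For every $m\geq0$, the motive $\tM(K_m)$ is a direct sum of Tate motives $\Lambda(j)[e]$ with $e\geq2j\geq0$.
\end{theo}

Let $\T_m$ be the smallest full subcategory that is closed under direct sums and extensions and contains $\Lambda(j)[e]$ for all $j\geq0$ and $e\geq2j+m$. Then
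\[ \T_m[1]=\T_{m+1}\subset\T_m,\qquad \T_m\otimes\T_{m'}\subset\T_{m+m'}, \]
and $\T_m$ is closed under sequential homotopy colimits. Tate motives are compact, and $H^{2k+t,k}(F,\Lambda)=0$ for $t>0$ and all $k\in\Z$. Hence, for every $w\geq0$,
\begin{equation}\label{eq:orth}
\Hom(\Lambda(w)[2w+m],M)=0\qquad\text{for }M\in\T_{m+1}.
\end{equation}

\subsection{The bar filtration}
Let $\sigma\colon\Sigma^mK_0\to K_m$ be the map that classifies the $m$-fold simplicial suspension of $\kappa_0$.

\begin{lem}\label{lem:bar}
Every morphism $\Lambda(w)[2w+m]\to\tM(K_m)$ factors through $\tM(\sigma)$.
\end{lem}
\begin{proof}
We show by induction on $m$ that $\tM(K_m)\in\T_m$ and that the cone of $\tM(\sigma)$ lies in $\T_{m+1}$. The lemma then follows from \eqref{eq:orth}. The case $m=0$ is covered by Theorem \ref{thm:EM}.

Let $m\geq1$. The complex $\Lambda(b)[2b+m-1]$ has no cohomology sheaves in positive degrees, so $K_m$ is the bar construction of the simplicial abelian sheaf $K_{m-1}$. The bar filtration has successive quotients $\Sigma^sK_{m-1}^{\wedge s}$ for $s\geq1$, and its first step is the suspension map $\Sigma K_{m-1}\to K_m$. By induction, the motive of the $s$-th quotient lies in $\T_{sm}$. Thus $\tM(K_m)\in\T_m$, and the cone of $\tM(K_{m-1})[1]\to\tM(K_m)$ lies in $\T_{2m}\subset\T_{m+1}$. The cone of $\tM(K_0)[m]\to\tM(K_{m-1})[1]$ lies in $\T_{m+1}$ by induction. Hence so does the cone of the composite.
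\end{proof}

\subsection{Proof of Theorem \ref{thm:instability}}
Let $z\in\tH^{a,b}(\Y)$ and $n>b$. If $a\le2b$, then $P^nz=0$ by Theorem \ref{thm:steenrod}(1). So assume that $a=2b+m$ with $m\geq1$, and put $w=b+n$. The class $P^nz$ is the composite
\[ \tM(\Y)\longrightarrow\tM(K_m)\xrightarrow{\ P^n\kappa_m\ }\Lambda(w)[2w+m], \]
where the first arrow is induced by the classifying map of $z$.

Write $\tM(K_m)=\bigoplus_\alpha\Lambda(j_\alpha)[e_\alpha]$ as in Theorem \ref{thm:EM}, and let
\[ \lambda_\alpha\in H^{2w+m-e_\alpha,\,w-j_\alpha}(F,\Lambda) \]
be the restriction of $P^n\kappa_m$ to the summand indexed by $\alpha$. We claim that $\lambda_\alpha\in\mm$. This is automatic unless $(e_\alpha,j_\alpha)=(2w+m,w)$. In that case the inclusion of the summand factors through $\tM(\sigma)$, by Lemma \ref{lem:bar}. Now $\sigma^*P^n\kappa_m$ is the suspension of $P^n\kappa_0$, which vanishes by Theorem \ref{thm:steenrod}(1) because $\kappa_0$ has bidegree $(2b,b)$. So $\lambda_\alpha=0$, and the claim follows.

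It remains to see that only finitely many summands contribute to $P^nz$. If $\lambda_\alpha\neq0$, then $0\le2w+m-e_\alpha\le w-j_\alpha$, which leaves finitely many bidegrees $(e_\alpha,j_\alpha)$. Moreover, a morphism from $\tM(\Y)$ to a direct sum of copies of a single $\Lambda(j)[e]$ factors through a finite subsum. Indeed, the terms of $\Y$ are of finite type, and their cohomology with coefficients in $\Lambda(j)$ vanishes in negative degrees. So the cohomology of $\Y$ is computed by a first quadrant spectral sequence whose first page commutes with such direct sums.

Therefore $P^nz$ is a finite sum $\sum\lambda_\alpha z_\alpha$ with $z_\alpha\in\tH^{e_\alpha,j_\alpha}(\Y)$ and $\lambda_\alpha\in\mm$.\qed

\end{document}
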